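\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{fact}{Fact}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\e}{\mathbb E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Strong Gaussian approximation of Laguerre, Jacobi, and general $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The eigenvalues of the classical $\beta$-ensembles concentrate around the zeros of orthogonal polynomials. We describe what remains after the zeros are subtracted. Each ensemble is coupled with one Gaussian field so that the characteristic polynomial equals the orthogonal polynomial times an exponential of the field, up to an error that decays as a power of the scale measured in eigenvalue spacings. The constants do not depend on the dimension $n$, on $\beta$, or on the parameters of the ensemble. For fixed $\beta$, it follows that the eigenvalue counting function is within $O(\sqrt{\log n})$ of a Gaussian process on the whole real line. No Gaussian process achieves a smaller order of error. The last two statements extend to all regular analytic potentials, with any number of cuts.
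\end{abstract}

\section{Introduction}

Each of the three classical $\beta$-ensembles is attached to a family of orthogonal polynomials, whose zeros predict the eigenvalues. Dette, Imhof, and Nagel \cite{DI07,DN09} bounded the error of this prediction, and Huang and Harrow \cite{HH22} sharpened their bounds. The aim of such results is to replace a random spectrum by an explicit object. The zeros are the first term of the replacement, and it is natural to ask for the second.

The second term is a logarithmically correlated Gaussian field. This is known at the level of finite-dimensional distributions \cite{Joh98,BMP22} and of the leading order of the maximum \cite{CFLW21,BLZ25}. A \emph{strong} approximation asks for more: the spectrum and the field must live on one probability space and be close everywhere. For independent samples, this is the theorem of Koml\'os, Major, and Tusn\'ady \cite{KMT75}. For the Hermite ensemble, Lambert and Paquette \cite{LP23} obtained a strong approximation at distance $n^{-1/9}$ from a spectrum of unit width. Later works \cite{LP20,LP25,AZ25} treat the neighborhood of a given point of the spectrum, or couple one point at a time. All of these rely on tridiagonal matrix models.

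This paper gives a strong approximation that reaches the scale of the eigenvalue spacing along the whole spectrum. It holds uniformly in all parameters of the Jacobi, Laguerre, and Hermite ensembles, so it covers soft edges, hard edges, and the transition between them. We deduce a Koml\'os--Major--Tusn\'ady theorem for the counting function, prove that its rate is optimal, and extend it to general potentials. The coupling uses no matrix model. It is built from the noise that drives a reversible diffusion of the eigenvalues.

The results are stated and compared with earlier work in Section \ref{s:r} and are proved in Section \ref{s:p}.

\section{Results} \label{s:r}

Throughout, $n\ge3$ is the number of eigenvalues $\lambda_1\ge\cdots\ge\lambda_n$, and $\beta>0$. Let
\begin{equation}
\chi(z):=\prod_{i=1}^n(z-\lambda_i),\qquad N(x):=\#\{i:\lambda_i>x\}.
\end{equation}
We write $\|\cdot\|_r:=(\e|\cdot|^r)^{1/r}$ and
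\begin{equation}
K_r:=1+1/\beta+\sqrt{r/\beta},\qquad r\ge2.
\end{equation}
The same Gaussian field serves for all ensembles. With independent standard real Gaussian variables $\gamma_1,\gamma_2,\ldots$, it is
\begin{equation}
X(\zeta):=\sum_{m=1}^\infty\frac{\gamma_m\zeta^m}{\sqrt m},\qquad|\zeta|<1.
\end{equation}

\subsection{Jacobi ensemble}

\begin{definition}[Jacobi ensemble]
For $a,b>0$, the eigenvalues have density proportional to
\begin{equation}
\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_{i=1}^n(1-\lambda_i)^{a-1}(1+\lambda_i)^{b-1},\qquad-1\le\lambda_i\le1.
\end{equation}
\end{definition}

Put $p:=2a/\beta-1$, $q:=2b/\beta-1$, and $M:=2n+p+q$. Let $P$ be the monic Jacobi polynomial of degree $n$ with parameters $p,q$. Its zeros are $y_1>\cdots>y_n$, and $N_P(x):=\#\{i:y_i>x\}$.

\begin{theorem}[Theorem 5 in Ref.~\cite{HH22}] \label{t:hh}
For some constants $C_1,C_2>0$ and all $\epsilon>0$,
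\begin{equation}
\Pr\big(\max_i|\lambda_i-y_i|>\epsilon\big)\le C_1ne^{-C_2(a+b)\epsilon^2}.
\end{equation}
\end{theorem}

We measure distances in eigenvalue spacings. The edges of the spectrum are
\begin{equation}
x_\pm:=\frac{q^2-p^2\pm4\sqrt{n(n+p)(n+q)(n+p+q)}}{M^2}\in[-1,1].
\end{equation}
Let $x_c$ be the midpoint of $[x_-,x_+]$ and $R$ be its half-length. For $0<\theta<\pi$ and $\eta>0$, let
\begin{equation} \label{eq:coord}
x(\theta):=x_c+R\cos\theta,\qquad z(\theta,\eta):=x_c+R\cosh(\eta+i\theta),\qquad\zeta(\theta,\eta):=e^{-\eta-i\theta}.
\end{equation}
The density of the Wachter law in the variable $\theta$, and its distribution function, are
\begin{equation} \label{eq:rho}
\rho(\theta):=\frac{MR^2\sin^2\theta}{2\pi(1-x(\theta)^2)},\qquad t(x(\theta)):=\int_0^\theta\rho(\phi)\,\mathrm d\phi.
\end{equation}
We extend $t$ continuously by constants outside $(x_-,x_+)$. The total mass $\bar n:=t(x_-)$ lies in $(n-2,n]$. For small $\eta$, the point $z(\theta,\eta)$ is about $\rho(\theta)\eta$ spacings above the spectrum.

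\subsubsection{Characteristic polynomial}

The closest earlier result concerns the Hermite ensemble.

\begin{theorem}[Ref.~\cite{LP23}] \label{t:lp}
Fix $\beta$, scale the Hermite ensemble to $[-1,1]$, and let $P$ be the corresponding monic Hermite polynomial. Write $z=(\zeta+1/\zeta)/2$ with $|\zeta|<1$. There is a coupling under which, with probability at least $1-e^{-cn^{1/45}}$,
\begin{equation} \label{eq:wick}
\chi(z)=P(z)\,\frac{e^{\sqrt{2/\beta}X(\zeta)}}{\e e^{\sqrt{2/\beta}X(\zeta)}}\,\big(1+O(n^{-1/15})\big)
\end{equation}
uniformly for $z$ in a given compact set with $|\im z|\ge n^{-1/9}$ or $|\re z|\ge1+n^{-2/9}/2$.
\end{theorem}

The expectation in (\ref{eq:wick}) is $(1-\zeta^2)^{-1/\beta}$. With $z,\zeta$ as in (\ref{eq:coord}), we therefore define the error
\begin{equation}
\mathcal E(\theta,\eta):=\sum_{i=1}^n\log\frac{z-\lambda_i}{z-y_i}-\sqrt{\frac2\beta}X(\zeta)-\frac1\beta\log(1-\zeta^2).
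\end{equation}
Theorem \ref{t:main} is the main result of this paper.

\begin{theorem} \label{t:main}
There is an absolute constant $C$ such that, for all $n,\beta,a,b$, the Jacobi ensemble can be coupled with $X$ as follows. For all $r\ge2$ and $h\ge CK_r$,
\begin{gather}
\|\mathcal E(\theta,\eta)\|_r\le CK_r^{3/2}h^{-1/2}\qquad\textnormal{whenever }\rho(\theta)\min\{\eta,1\}\ge h,\label{eq:main1}\\
\Big\|\sup_{h/\rho(\theta)\le\eta\le\sin\theta}|\mathcal E(\theta,\eta)|\Big\|_r\le Cn^{1/r}K_r^{3/2}h^{-1/2}.\label{eq:main2}
\end{gather}
\end{theorem}

For fixed $\beta$, the error at a given point tends to zero as soon as the number $h$ of spacings tends to infinity. Taking $r$ of order $\log n$, it tends to zero uniformly once $h\gg(\log n)^{3/2}$. In the bulk, Theorem \ref{t:lp} requires $h\gtrsim n^{8/9}$. We do not claim that the exponents in (\ref{eq:main1}) are optimal.

\subsubsection{Counting function and eigenvalues}

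For $h>0$, define the centered Gaussian process
\begin{equation}
Y_h(x(\theta)):=\frac1\pi\sqrt{\frac2\beta}\,\im X\big(\zeta(\theta,h/\rho(\theta))\big)\qquad\textnormal{if }h\le t(x(\theta))\le\bar n-h,
\end{equation}
and put $Y_h(x):=0$ for all other real $x$. It is the field smoothed over $h$ spacings.

\begin{theorem} \label{t:kmt}
There is an absolute constant $C$ such that, under the coupling of Theorem \ref{t:main}, for all $r\ge2$ and $h\ge CK_r$,
\begin{equation}
\sup_{x\in\mathbb R}\|N(x)-N_P(x)-Y_h(x)\|_r\le Ch,\qquad\Big\|\sup_{x\in\mathbb R}|N(x)-N_P(x)-Y_h(x)|\Big\|_r\le Cn^{1/r}h.
\end{equation}
\end{theorem}

Take $r=D\log n$ with $D\ge2$, and $h=CK_r$. By Markov's inequality, with probability at least $1-n^{-D}$,
\begin{equation} \label{eq:kmt}
\sup_{x\in\mathbb R}|N(x)-N_P(x)-Y_h(x)|=O\big(1+1/\beta+\sqrt{D\log n/\beta}\big).
\end{equation}
For fixed $\beta$, the rate cannot be improved by any choice of the process or of the coupling.

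\begin{theorem} \label{t:low}
There is an absolute constant $c>0$ with the following property. For each $\beta$, all $n\ge n_0(\beta)$, all $a,b$, every Gaussian process $Z$ on $\mathbb R$ (of any mean), and every coupling,
\begin{equation}
\Pr\Big(\sup_{x\in\mathbb R}|N(x)-Z(x)|>c\sqrt{\log n/\beta}\Big)\ge1/4.
\end{equation}
\end{theorem}

In terms of individual eigenvalues, we obtain the following refinement of Theorem \ref{t:hh}.

\begin{corollary} \label{c:eig}
Fix $\beta$ and let $h=CK_{2\log n}$. With probability tending to $1$ as $n\to\infty$, uniformly in $a,b$,
\begin{gather}
\max_i|t(\lambda_i)-t(y_i)+Y_h(y_i)|\le C_\beta\sqrt{\log n\log\log n},\label{eq:eig1}\\
\max_i|t(\lambda_i)-t(y_i)|\le\frac1\pi\sqrt{\frac2\beta}\log n+C_\beta\sqrt{\log n}.\label{eq:eig2}
\end{gather}
\end{corollary}

When $a+b$ is of order $n$, Theorem \ref{t:hh} locates the bulk eigenvalues to $\sqrt{n\log n}$ spacings. The leading constant in (\ref{eq:eig2}) is the one found for fixed regular potentials in Refs.~\cite{CFLW21,BLZ25}. Since $t$ is constant outside $[x_-,x_+]$, the corollary does not bound how far an eigenvalue can go beyond an edge.

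\subsection{Laguerre and Hermite ensembles}

\begin{definition}[Laguerre and Hermite ensembles]
The density is proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_iw(\lambda_i)$. In the Laguerre case, $w(x)=x^{b-1}e^{-x/2}$ on $(0,\infty)$ with $b>0$. In the Hermite case, $w(x)=e^{-x^2/2}$ on $\mathbb R$.
\end{definition}

We keep the notation above, with the following changes. In the Laguerre case, $P$ is the monic multiple of $L_n^{(q)}(x/\beta)$, where $q=2b/\beta-1$, and
\begin{equation}
x_\pm=\beta\big(2n+q\pm2\sqrt{n(n+q)}\big),\qquad\rho(\theta)=\frac{R^2\sin^2\theta}{2\pi\beta x(\theta)}.
\end{equation}
In the Hermite case, $P$ is the monic multiple of $H_n(x/\sqrt\beta)$, $x_\pm=\pm\sqrt{2\beta n}$, and $\rho(\theta)=(2n/\pi)\sin^2\theta$.

\begin{theorem} \label{t:lh}
Theorems \ref{t:main}, \ref{t:kmt}, \ref{t:low} and Corollary \ref{c:eig} hold for the Laguerre and Hermite ensembles.
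\end{theorem}

\subsection{General potentials}

\begin{definition}[regular ensemble]
Let $W$ be real analytic on $\mathbb R$, with $W(x)\ge(1+\epsilon)\log(1+x^2)$ for some $\epsilon>0$ and all large $|x|$. Take $w=e^{-\beta nW/2}$ in the previous definition, and let $\mu_W$ be the equilibrium probability measure. The ensemble is regular if the following hold. The support of $\mu_W$ consists of disjoint intervals $\Sigma_1,\ldots,\Sigma_L$. The density of $\mu_W$ is positive inside them and vanishes like a square root at their endpoints. The function $W(x)-2\int\log|x-y|\,\mathrm d\mu_W(y)$ attains its minimum only on the support.
\end{definition}

\begin{theorem} \label{t:gen}
Fix $\beta$ and a regular ensemble. There are centered Gaussian processes $Y^{(n)}$ and couplings such that, with probability tending to $1$,
\begin{equation}
\sup_{x\in\mathbb R}\big|N(x)-n\mu_W((x,\infty))-Y^{(n)}(x)\big|\le C_W\sqrt{\log n/\beta}.
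\end{equation}
The restrictions of $Y^{(n)}$ to the intervals $\Sigma_l$ are independent, reparametrized copies of the Hermite process $Y_h$. The lower bound of Theorem \ref{t:low} also holds, with $n_0$ depending on $W$.
\end{theorem}

\section{Proofs} \label{s:p}

The proof of Theorem \ref{t:main} has three ingredients. The first is a local law, obtained by the loop equation method of Bourgade, Mody, and Pain \cite{BMP22}, which we make uniform in the parameters. The second is the evolution of $\log\chi$ along characteristics under a Dyson-type diffusion, as in Huang and Landon \cite{HL19}; the generator was used for normal approximation in Ref.~\cite{LLW19}. This writes $\log\chi$ as a stochastic integral plus a small error. The third turns the stochastic integral into a Gaussian field, by matching the Haar functions of the empirical measure with those of the Wachter law at every instant. Haar expansions are a classical tool for the strong approximation of empirical processes \cite{KMT75,Kol94}.

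The symbols $\lesssim$, $\gtrsim$, and $\asymp$ hide absolute constants. We fix $r\ge2$ and write $K=K_r$. Note that $K_{2r}\le2K$.

\subsection{Preliminaries}

For $z\notin[-1,1]$, write $z=(\xi+1/\xi)/2$ with $|\xi|<1$, and put
\begin{equation}
s:=\sqrt{z^2-1}=\frac{1/\xi-\xi}2,\quad V:=\frac{2|\xi|}{1-|\xi|^2},\quad f_z(x):=\frac{\sqrt{1-x^2}}{z-x},\quad g_z(x):=\frac s{z-x}.
\end{equation}
For $x=\cos\phi$ and $k_\pm:=\xi e^{\pm i\phi}/(1-\xi e^{\pm i\phi})$, we have $f_z=i(k_--k_+)$ and $g_z=1+k_++k_-$. Hence $2\re g_z=\sum_\pm(1-|\xi|^2)|1-\xi e^{\pm i\phi}|^{-2}$, and
\begin{equation} \label{eq:ker}
0<\re g_z\le1+2V,\qquad|f_z|^2\le2V\re g_z,\qquad|\partial_\phi f_z|,|\partial_\phi g_z|\le V\re g_z.
\end{equation}
If $z=\cosh(y+i\psi)$ with $y>0$, then $V=1/\sinh y$ and
\[
|z-x|^2=(1-x^2)\sinh^2y+(x\cosh y-\cos\psi)^2.
\]
Together with $\int_0^\pi\re g_z\,\mathrm d\phi=\pi$, this gives
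\begin{equation} \label{eq:ker2}
\max_{[-1,1]}|f_z|=V,\qquad\int_{-1}^1|\mathrm df_z|\le\pi V,\qquad V|\im z|\le|s|.
\end{equation}

Let $\mu:=\sum_i\delta_{\lambda_i}$, and let $\bar\mu$ be the image of $\rho(\theta)\,\mathrm d\theta$ under $x(\theta)$. Let
\[
\mu_0:=\bar\mu+\max\{-p,0\}\delta_1+\max\{-q,0\}\delta_{-1}.
\]
Let $G(z):=\int(z-x)^{-1}\,\mathrm d\mu(x)$, define $G_0$ likewise from $\mu_0$, and put
\begin{equation}
v:=s\Big(2G+\frac p{z-1}+\frac q{z+1}\Big),\qquad v_0:=\frac Ms\sqrt{(z-x_+)(z-x_-)},
\end{equation}
where $v_0\to M$ at infinity. The definition of $x_\pm$ is equivalent to
\begin{equation} \label{eq:disc}
M^2(z-x_+)(z-x_-)=\big(p(z+1)+q(z-1)\big)^2+4n(n+p+q)(z^2-1).
\end{equation}
So $v_0/s$ has residues $|p|,|q|$ at $1,-1$, and Stieltjes inversion yields
\[
v_0=2\int g_z\,\mathrm d\bar\mu+|p|g_z(1)+|q|g_z(-1).
\]
Thus $\re v_0>0$, the mass of $\mu_0$ is $n$, and $v_0$ is obtained from $v$ by replacing $G$ with $G_0$.

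\begin{lemma} \label{l:geo}
For $z=z(\theta,\eta)$, $\rho=\rho(\theta)$, and $t=t(x(\theta))$,
\begin{gather}
\rho\le M,\qquad\rho\lesssim n,\qquad|\rho'/\rho|\le2/\sin\theta,\qquad\rho\sin\theta\asymp\min\{t,\bar n-t\},\label{eq:geo1}\\
V\lesssim\frac{\sqrt{M/\rho}}{\sinh(\eta/2)},\qquad\re v_0\gtrsim\sqrt{M\rho}.\label{eq:geo2}
\end{gather}
Consequently, $\re v_0\gtrsim(1+V)\rho\min\{\eta,1\}$.
\end{lemma}

\begin{proof}
Let $x_0:=x(\theta)$, $\varphi_+(z):=(x_+-z)/(1-z)$, and $\varphi_-(z):=(z-x_-)/(1+z)$. Then $\rho=M\varphi_+(x_0)\varphi_-(x_0)/(2\pi)\le M$. Differentiating the two factors gives
\[
-\tan(\theta/2)\le\rho'/\rho\le\cot(\theta/2).
\]
Suppose that $\theta\le\pi/2$; the other case is symmetric. For $\phi\le\theta$, we get $\sin^2(\phi/2)/\sin^2(\theta/2)\le\rho(\phi)/\rho\le2$, so that $t\asymp\rho\theta$. For $\pi/2\le\phi\le2\pi/3$, we get $\rho(\phi)\ge\rho/4$, so that $\bar n-t\gtrsim\rho$. This proves (\ref{eq:geo1}).

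Write $x_+-z=\omega^2$ with $\omega:=\sqrt{2R}\sin((\theta-i\eta)/2)$. For $-1\le x\le x_0$, the concavity of $1-x^2$ gives $1-x^2\le(1-x_0^2)(x_+-x)/(x_+-x_0)$. Also,
\[
|z-x|^2=|x_+-x-\omega^2|^2\ge4(x_+-x)(\im\omega)^2.
\]
Since $x_+-x_0=2R\sin^2(\theta/2)$ and $(\im\omega)^2=2R\cos^2(\theta/2)\sinh^2(\eta/2)$, we obtain
\begin{equation}
|f_z(x)|^2\le\frac{1-x_0^2}{4R^2\sin^2\theta\sinh^2(\eta/2)}=\frac M{8\pi\rho\sinh^2(\eta/2)}.
\end{equation}
The case $x\ge x_0$ is symmetric. The bound on $V$ follows from (\ref{eq:ker2}).

We have $v_0=M\sqrt{\varphi_+}\sqrt{\varphi_-}$, and the two roots have imaginary parts of opposite signs. Hence $\re v_0\ge M\re\sqrt{\varphi_+}\re\sqrt{\varphi_-}$. Put $\delta:=1-x_+$. As a function of $\omega$ in the right half-plane, $\re\sqrt{\varphi_+}=\re(\omega/\sqrt{\delta+\omega^2})$ is positive and harmonic. Its boundary values are at least $1$ where $|\im\omega|>\sqrt\delta$. By the Poisson formula and $(\re\omega)^2\ge x_+-x_0$,
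\begin{equation}
\re\sqrt{\varphi_+(z)}\ge\frac2\pi\arctan\frac{\re\omega}{\sqrt\delta}\ge\frac2\pi\sqrt{\varphi_+(x_0)}.
\end{equation}
The same holds for $\varphi_-$, which completes the proof.
\end{proof}

\subsection{Local law}

Consider the operator
\begin{equation}
\mathcal L:=\sum_i\Big[\frac2\beta(1-\lambda_i^2)\partial_i^2+\Big(q-p-(p+q+2)\lambda_i+\sum_{j\ne i}\frac{2(1-\lambda_i^2)}{\lambda_i-\lambda_j}\Big)\partial_i\Big].
\end{equation}
If $F$ is smooth and symmetric and $H$ is continuously differentiable, then $\mathcal LF$ is bounded and
\begin{equation} \label{eq:ibp}
\e[H\mathcal LF]=-\frac2\beta\e\sum_i(1-\lambda_i^2)\partial_iH\partial_iF.
\end{equation}
There are no boundary terms because $a,b,\beta>0$. Let
\begin{gather}
\Psi(z):=\int\log(z-x)\,\mathrm d(\mu-\mu_0)(x),\qquad u:=s(G-G_0),\\
D:=\int f_z^2\,\mathrm d\mu,\qquad D_0:=\int f_z^2\,\mathrm d\mu_0.
\end{gather}
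A direct calculation gives
\begin{equation}
\mathcal L\Psi=(z^2-1)G^2+\big(p(z+1)+q(z-1)\big)G-n(n+p+q)+(1-2/\beta)D.
\end{equation}
By (\ref{eq:disc}) and $v=v_0+2u$, this reads
\begin{equation} \label{eq:gen}
\mathcal L\Psi=U+(1-2/\beta)D,\qquad U:=(v^2-v_0^2)/4=u(u+v_0).
\end{equation}

\begin{lemma} \label{l:ll}
There is an absolute constant $C$ such that $\re v_0\ge CK(1+V)$ implies
\begin{equation}
\|u\|_{2r}\lesssim KV,\qquad\|D-D_0\|_r\lesssim KV(1+V).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to prove the first bound with $r$ in place of $2r$. Put $\alpha:=\re v_0$, $A:=\alpha|v_0|$, and $S:=\sum_i\re g_z(\lambda_i)$. Since $p,q>-1$, (\ref{eq:ker}) and the hypothesis give
\[
0\le2S\le\re v+2(1+2V)\le\re v+\alpha/2.
\]
From $v^2=v_0^2+4U$, we get $(\re v)^2\le\alpha^2+4|U|$ and $|\re v\,\im v|\le A+2|U|$. Also, $\alpha|v|\le2A+|U|$. Therefore,
\begin{equation}
S^2+|v|S\lesssim A+|U|.
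\end{equation}

Apply (\ref{eq:ibp}) with $F=\Psi$ and $H=\bar U|U|^{r-2}$. We have $|\partial_iH|\le r|U|^{r-2}|\partial_iU|$ and $\partial_iU=v\,\partial_ig_z(\lambda_i)$. By (\ref{eq:ker}), (\ref{eq:ker2}), and (\ref{eq:gen}),
\begin{equation}
\e|U|^r\lesssim KV\e\big[S|U|^{r-1}\big]+K^2V^2\e\big[|v|S|U|^{r-2}\big].
\end{equation}
H\"older's inequality gives $\|U\|_r\lesssim KV(A+\|U\|_r)^{1/2}$. Since $KV\le\sqrt A$, we get $\|U\|_r\lesssim KV\sqrt A$. The same bound holds for $\|U\|_{2r}$.

If $|u+v_0|\ge|v_0|/2$, then $|u|\le2|U|/|v_0|$. Otherwise, $|u|\asymp|v_0|$. In that case $|U|\gtrsim A$, because $\re(u+v_0)=(\re v+\alpha)/2\ge\alpha/4$. Thus,
\begin{equation}
\|u\|_r\lesssim\frac{\|U\|_r}{|v_0|}+\frac{|v_0|\|U\|_{2r}^2}{A^2}\lesssim KV+\frac{K^2V^2}\alpha\lesssim KV.
\end{equation}

Finally, $f_z^2=\partial_z(sg_z)-1$, so that
\begin{equation}
D-D_0=\partial_z(su)=\frac{1+\xi^2}{1-\xi^2}u-\xi\partial_\xi u.
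\end{equation}
On the circle of radius $(1-|\xi|)/2$ about $\xi$, the quantities $1+V$ and $\re v_0$ change by bounded factors, the latter by Harnack's inequality. So the first bound holds on this circle if $C$ is large. Cauchy's estimate gives the second bound.
\end{proof}

Let $\kappa:=C_0K$ with a large absolute constant $C_0$. Call $(t,h)$ \emph{admissible} if $\kappa\le h\le\min\{t,\bar n-t\}$. Let $z[t,h]$ be the point $z(\theta,\eta)$ with $t(x(\theta))=t$ and $\eta=h/\rho(\theta)$. By Lemma \ref{l:geo}, $\eta\lesssim\sin\theta$ and $\rho\min\{\eta,1\}\asymp h$ at such points. Hence Lemma \ref{l:ll} applies there. Lemma \ref{l:geo} also gives
\begin{equation} \label{eq:len}
\frac{|\mathrm d\theta|+|\mathrm d\eta|}\eta\lesssim\frac{|\mathrm dt|+|\mathrm dh|}h.
\end{equation}
Two admissible pairs $(t,h),(t',h)$ are joined by an admissible path that rises with slope $1$ and then descends with slope $-1$. In the metric (\ref{eq:len}), its length is $O(\log(2+|t-t'|/h))$.

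\begin{lemma} \label{l:count}
For admissible pairs and $t=t(x)$,
\begin{gather}
\|\im\Psi(z[t,h])-\pi(N(x)-t)\|_r\lesssim h,\label{eq:count1}\\
\|\Psi(z[t,h])-\Psi(z[t',h])\|_r\lesssim K\log(2+|t-t'|/h).\label{eq:count2}
\end{gather}
\end{lemma}

\begin{proof}
Let $z=z[t,h]$ and $y=\im z$. Then $y\asymp R\eta\sin\theta$ and $|z-x|\lesssim y$. By Lemma \ref{l:ll} and (\ref{eq:ker2}), $\|G-G_0\|_r\lesssim K/y$. Since $|\mathrm dz|\lesssim R\sin\theta(|\mathrm d\theta|+|\mathrm d\eta|)$, integration along the path above proves (\ref{eq:count2}).

For every real $\lambda$,
\begin{equation}
\Big|\im\log(z-\lambda)-\pi1_{\lambda>x}-y\re\frac1{z-\lambda}\Big|\lesssim\frac{y^2}{|z-\lambda|^2}.
\end{equation}
This is trivial for $|z-\lambda|\lesssim y$ and follows from Taylor's formula otherwise. Integrating against $\mu$ and $\mu_0$ bounds the difference in (\ref{eq:count1}) by a constant times $1+y|G-G_0|+y|\im G_0|$. We have $|1\pm x|\le|1\pm z|+O(y)\lesssim|1\pm z|$. The formula for $v_0$ in terms of $G_0$, with $p,q>-1$, then gives
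\begin{equation}
y|\im G_0|\le1+\frac{y|v_0|}{2|s|}\lesssim1+\frac{MR^2\eta\sin^2\theta}{1-x^2}\lesssim h.\qedhere
\end{equation}
\end{proof}

Lemma \ref{l:count} controls intervals away from the edges. The edges are handled by a bootstrap. Let $B$ be $\kappa$ plus the $L^r$ norms of the numbers of eigenvalues in $\{t(x)\le\kappa\}$ and $\{t(x)\ge\bar n-\kappa\}$. Splitting an interval $J\subseteq[-1,1]$ into three parts, we obtain
\begin{equation} \label{eq:dis}
\|\mu(J)-\bar\mu(J)\|_r\lesssim B+K\log(2+\bar\mu(J)/K)\lesssim B(1+\bar\mu(J)/B)^{1/4}.
\end{equation}
We will show below that $B\lesssim K$.

\subsection{Matching Haar functions}

Bisect $[-1,1]$ repeatedly into intervals of equal $\bar\mu$-mass. The cells of level $j$ have mass $\bar n2^{-j}$. Let $\nu$ be $\mu$ or $\bar\mu$. If the two halves $I',I''$ of a cell $I$ have $\nu$-masses $m',m''$, put
\begin{equation}
H_I^\nu:=\Gamma(m',m'')\Big(\frac{1_{I'}}{m'}-\frac{1_{I''}}{m''}\Big),\qquad\Gamma(m',m''):=\sqrt{\frac{m'm''}{m'+m''}},
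\end{equation}
with $H_I^\nu:=0$ and $\Gamma:=0$ if $m'm''=0$. We add an index $I=\emptyset$ for the normalized constant function. The nonzero $H_I^\nu$ are orthonormal in $L^2(\nu)$, and they form a basis when $\nu=\bar\mu$. For a function $f$, let $c_I^\nu:=\int fH_I^\nu\,\mathrm d\nu$ and
\begin{equation}
\mathcal R(f):=\sum_I|c_I^\mu-c_I^{\bar\mu}|^2+\Big(\int|f|^2\,\mathrm d\mu-\sum_I|c_I^\mu|^2\Big).
\end{equation}

\begin{lemma} \label{l:haar}
If $f$ is continuous, vanishes at $1$, and has total variation $T$, then $\|\mathcal R(f)\|_{r/2}\lesssim BT^2$.
\end{lemma}

\begin{proof}
Since $|f|\le T$, we have $\mathcal R(f)\lesssim nT^2$. So assume that $B<\bar n$, and let $j_0$ be the level whose cells have mass in $[B,2B)$. Let $T_I$ be the variation of $f$ on $I$. On each level, $\sum_IT_I^2\le T^2$.

The cells of level at least $j_0$ and the last term of $\mathcal R(f)$ involve only the part of $f$ orthogonal to the functions that are constant on the cells of level $j_0$. They contribute at most $2\sum_I(\mu(I)+\bar\mu(I))T_I^2$, where the sum is over level $j_0$. By (\ref{eq:dis}), this has norm $O(BT^2)$.

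Now let $I$ be a cell of level less than $j_0$ and of mass $m\ge B$. Then $c_I^\nu$ is $\Gamma$ times the difference of the $\nu$-averages of $f$ over $I'$ and $I''$. If a half contains no eigenvalue, take any value of $f$ on it as the $\mu$-average. Write $\Delta:=\mu-\bar\mu$. As $\Gamma^2$ is $1$-Lipschitz in each variable,
\begin{equation}
|\Gamma(\mu(I'),\mu(I''))-\sqrt m/2|\le2\big(|\Delta(I')|+|\Delta(I'')|\big)/\sqrt m.
\end{equation}
Let $f^\mu,f^{\bar\mu}$ be the two averages over $I'$. Integration by parts gives
\begin{equation}
\frac m2|f^\mu-f^{\bar\mu}|=\Big|\int_{I'}(f-f^\mu)\,\mathrm d\Delta\Big|\le T_I|\Delta(I')|+\int_{I'}|\Delta(I'\cap(x,1])|\,|\mathrm df(x)|.
\end{equation}
The same holds for $I''$. By (\ref{eq:dis}) and Minkowski's inequality,
\[
\|c_I^\mu-c_I^{\bar\mu}\|_r^2\lesssim T_I^2B\sqrt{B/m}.
\]
The same argument applies to $I=\emptyset$, with $m=\bar n$ and $T_I=T$. The sum over the levels is geometric.
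\end{proof}

\subsection{Characteristic polynomial: Proof of Theorem \ref{t:main}}

\paragraph{The diffusion.}
The form $(2/\beta)\e\sum_i(1-\lambda_i^2)(\partial_iF)^2$, defined on smooth functions on the compact ordered simplex, is closable because the density is continuous and positive in the interior. Its closure is a regular, strongly local Dirichlet form. It therefore defines a conservative diffusion $\lambda(\tau)$ that is reversible for the Jacobi ensemble \cite{FOT11}. We run it in stationarity for $-\infty<\tau\le0$.

By (\ref{eq:ibp}), the Fukushima decomposition, and its chain rule \cite[Chapter 5]{FOT11}, there are independent Brownian motions $B_1,\ldots,B_n$ such that
\begin{equation} \label{eq:ito}
\mathrm dF=\mathcal LF\,\mathrm d\tau+\frac2{\sqrt\beta}\sum_i\sqrt{1-\lambda_i^2}\,\partial_iF\,\mathrm dB_i
\end{equation}
for every smooth symmetric $F$. This holds for all $a,b,\beta>0$, whether or not the eigenvalues collide.

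\paragraph{The coupling.}
Let $\mu_\tau$ be the empirical measure at time $\tau$, and let $B'_I$ be further independent Brownian motions. Define
\begin{equation}
\mathrm dW_I:=\sum_iH_I^{\mu_\tau}(\lambda_i(\tau))\,\mathrm dB_i+1\{H_I^{\mu_\tau}=0\}\,\mathrm dB'_I.
\end{equation}
By orthonormality and L\'evy's theorem, the $W_I$ are independent Brownian motions. Hence $W(f):=\sum_Ic_I^{\bar\mu}W_I$ is a cylindrical Brownian motion on $L^2(\bar\mu)$.

The functions $e_m(x(\phi)):=\sqrt{2/(\pi\rho(\phi))}\sin m\phi$ are orthonormal in $L^2(\bar\mu)$. For $z=z(\theta,\eta)$ and $\zeta=\zeta(\theta,\eta)$, we have
\begin{equation} \label{eq:exp}
f_z=\sqrt M\sum_{m\ge1}\zeta^me_m\quad\textnormal{on }(x_-,x_+),\qquad D_0=\frac{M\zeta^2}{1-\zeta^2}.
\end{equation}
The variables
\begin{equation}
\gamma_m:=-\sqrt{2mM}\int_{-\infty}^0e^{mM\tau}\,\mathrm dW(e_m)
\end{equation}
are independent standard Gaussians. They define $X$, which is thereby coupled with $\lambda(0)$. The coupling does not depend on $r$.

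\paragraph{The error.}
Suppose that $h:=\rho(\theta)\min\{\eta,1\}\ge C_1K$, where $C_1$ is large enough for Lemma \ref{l:ll} to apply. We take $C_0$ so large that this holds at all admissible points. Let $z_\tau:=z(\theta,\eta-M\tau)$. Lemma \ref{l:ll} applies at every $z_\tau$, and $\Psi(z_\tau)\to0$ as $\tau\to-\infty$.

We have $v_0u=M\partial_\eta\Psi$, so the motion of $z_\tau$ cancels the linear term in (\ref{eq:gen}). By (\ref{eq:ito}),
\begin{equation} \label{eq:flow}
\Psi(z)=\int_{-\infty}^0\big(u^2+(1-2/\beta)D\big)\,\mathrm d\tau-\frac2{\sqrt\beta}\int_{-\infty}^0\sum_if_{z_\tau}(\lambda_i)\,\mathrm dB_i,
\end{equation}
where the integrands are evaluated at $z_\tau$ and $\lambda(\tau)$. Let us drop $u^2$, replace $D$ by $D_0$, and replace $\sum_if_{z_\tau}(\lambda_i)\,\mathrm dB_i$ by $\mathrm dW(f_{z_\tau})$. By (\ref{eq:exp}), the right-hand side becomes
\begin{equation}
\Psi_*(\zeta):=\sqrt{\frac2\beta}X(\zeta)+\Big(\frac1\beta-\frac12\Big)\log(1-\zeta^2).
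\end{equation}

Lemma \ref{l:geo} gives $\int_{-\infty}^0(V+V^2)\,\mathrm d\tau\lesssim1/h$. By stationarity and Lemma \ref{l:ll}, the first two changes cost $O(K^2/h)$ in $L^r$. The difference of the two stochastic integrals has quadratic variation $\int\mathcal R(f_{z_\tau})\,\mathrm d\tau$. By Lemma \ref{l:haar} and (\ref{eq:ker2}), its $L^{r/2}$ norm is $O(B/h)$. The Burkholder--Davis--Gundy inequality for continuous martingales holds with constant $O(\sqrt r)$ \cite{BY82}. Thus,
\begin{equation} \label{eq:pre}
\|\Psi(z)-\Psi_*(\zeta)\|_r\lesssim K^2/h+K\sqrt{B/h}.
\end{equation}

\paragraph{The edges.}
If $\bar n\le2\kappa$, then $B\lesssim K$ trivially. Otherwise, consider the points $z[\kappa,\kappa]$ and $z[\bar n-\kappa,\kappa]$. There $\eta\asymp\sin\theta$, so that
\begin{equation} \label{eq:var}
\Var\im X(\zeta)=\frac14\log\Big(1+\frac{\sin^2\theta}{\sinh^2\eta}\Big)
\end{equation}
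is bounded, and $\|\im\Psi_*\|_r\lesssim K$. By (\ref{eq:count1}) and (\ref{eq:pre}), $B\lesssim K+\sqrt{KB}$. Since $B$ is finite, $B\lesssim K$. Therefore,
\begin{equation} \label{eq:post}
\|\Psi(z)-\Psi_*(\zeta)\|_r\lesssim K^{3/2}h^{-1/2}.
\end{equation}

\paragraph{The zeros.}
Take $r=2$ and let $\beta\to\infty$ with $n,p,q$ fixed. By Theorem \ref{t:hh}, $\lambda_i\to y_i$ in probability. Hence (\ref{eq:post}) gives
\begin{equation}
\Big|\sum_i\log(z-y_i)-\int\log(z-x)\,\mathrm d\mu_0(x)+\frac12\log(1-\zeta^2)\Big|\lesssim h^{-1/2}.
\end{equation}
Combining this with (\ref{eq:post}) proves (\ref{eq:main1}).

For (\ref{eq:main2}), cover the region by discs in the variable $\eta+i\theta$, each of radius $\eta/4$. By Lemma \ref{l:geo}, $\rho\eta$ changes by a bounded factor on each doubled disc, and $O(n2^{-j})$ discs suffice for the part where $\rho\eta\asymp2^j$. So there are $O(n)$ discs in total. Since $\mathcal E$ is holomorphic, its supremum on a disc is at most a constant times the average of $|\mathcal E|$ on the doubled disc. We apply (\ref{eq:main1}) to these averages and sum their $r$th moments. \qed

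\subsection{Counting function: Proofs of Theorem \ref{t:kmt} and Corollary \ref{c:eig}}

\begin{proof}[Proof of Theorem \ref{t:kmt}]
Let $h\ge\kappa$. We first prove both bounds with $t(x)$ in place of $N_P(x)$. This is trivial if $\bar n<2h$, so assume otherwise.

If $h\le t(x)\le\bar n-h$, then (\ref{eq:count1}) and (\ref{eq:post}) give $\|N(x)-t(x)-Y_h(x)\|_r\lesssim h$. By (\ref{eq:dis}) and $B\lesssim K$, the number of eigenvalues in each of the two remaining regions has norm $O(h)$. This bounds the supremum of $|N-t|$ over those regions.

Divide the middle region into at most $n$ cells of mass at most $h$. We have $\|\partial_\eta X\|_r=\|\partial_\theta X\|_r\lesssim\sqrt r/\eta$. By (\ref{eq:len}), the oscillation of $Y_h$ on a cell has norm $O(\sqrt{r/\beta})$. Since $N$ and $t$ are monotone, the supremum of $|N-t-Y_h|$ over a cell has norm $O(h)$. Summing $r$th moments over the cells proves the uniform bound.

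Finally, take $r=2$ and a constant $h$, and let $\beta\to\infty$ with $n,p,q$ fixed. This gives $\sup_x|N_P(x)-t(x)|\lesssim1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:eig}]
Constants may depend on $\beta$ here. View $Y_h$ as a function of $t$. We have $N(\lambda_i)=i-1$ and $t(y_i)=i+O(1)$. So (\ref{eq:kmt}) gives, with high probability,
\begin{equation} \label{eq:impl}
t(\lambda_i)-t(y_i)=-Y_h(t(\lambda_i))+O(\sqrt{\log n})\qquad\textnormal{for all }i.
\end{equation}
With high probability, the oscillation of $Y_h$ on every cell of the previous proof is also $O(\sqrt{\log n})$.

By (\ref{eq:var}), $\Var Y_h\le(\log n+O(1))/(\pi^2\beta)$. A Gaussian union bound over the endpoints of the cells gives (\ref{eq:eig2}).

Next, $\e|X(\zeta)-X(\zeta')|^2=2\log\cosh(d/2)\le d$, where $d$ is the hyperbolic distance from $\zeta$ to $\zeta'$. The hyperbolic metric is dominated by the left-hand side of (\ref{eq:len}). Hence
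\[
\Var(Y_h(t)-Y_h(t'))=O(\log(2+|t-t'|)).
\]
This remains true outside the middle region, since $\Var Y_h=O(1)$ at its two ends. A union bound over pairs of endpoints with $|t-t'|=O(\log n)$ turns (\ref{eq:impl}) into (\ref{eq:eig1}).
\end{proof}

\subsection{Optimality: Proof of Theorem \ref{t:low}}

Let $m:=\lfloor c_1\sqrt{\log n/\beta}\rfloor$ with a small absolute constant $c_1$. We use two statements, which hold uniformly in $a,b$ as $n\to\infty$.
\begin{enumerate}
\item[(A)] With probability tending to $1$, some interval of $\bar\mu$-mass at most $m/4$ in the bulk $\mathcal B:=\{\bar n/8\le t(x)\le7\bar n/8\}$ contains $m$ eigenvalues.
\item[(B)] $\Pr(|\mu(I)-\bar\mu(I)|>m/24)\to0$, uniformly over intervals $I$ of $\bar\mu$-mass at most $m$.
\end{enumerate}
Statement (B) follows from (\ref{eq:dis}) with $r=2$.

We prove (A). By Lemma \ref{l:geo}, $|t'(x)|\asymp n/R$ and $1\pm x\gtrsim R$ on $\mathcal B$. Group the eigenvalues with indices in $[n/4,3n/4]$ into $J\asymp n/m$ blocks of $m$ consecutive ones. By (\ref{eq:eig2}), they all lie in $\mathcal B$ with probability tending to $1$. Call a block \emph{narrow} if it lies in $\mathcal B$ and has diameter at most $4R/J$. If all blocks lie in $\mathcal B$, at least half of them are narrow. Call a block \emph{crowded} if it lies in $\mathcal B$ and spans mass at most $m/4$.

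Contract a narrow block towards its mean by a small absolute factor $\epsilon$. The block becomes crowded, and the other blocks do not move. This map is injective and has Jacobian $\epsilon^{m-1}$. The interaction within the block is multiplied by $\epsilon^{\beta m(m-1)/2}$. The function
\[
x\mapsto(1-x)^a(1+x)^b\prod_{k\textnormal{ outside the block}}|x-\lambda_k|^\beta
\]
is log-concave on the span of the block. By Jensen's inequality, its product over the block does not decrease. The remaining factor $\prod(1-\lambda_i^2)^{-1}$ changes by at most $e^{O(m)}$. Therefore,
\begin{multline}
\Pr(\textnormal{no block is crowded and block $j$ is narrow})\\
\le e^{O(\beta m^2+m)}\Pr(\textnormal{block $j$ is the only crowded block}).
\end{multline}
The events on the right are disjoint. Summing over $j$, the probability that all blocks lie in $\mathcal B$ and none is crowded is at most $2e^{O(\beta m^2+m)}/J$. This tends to $0$ if $c_1$ is small, which proves (A).

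Now suppose that $\sup_x|N(x)-Z(x)|\le m/48$ with probability at least $3/4$. Let $\mathcal F$ be the family of intervals $I=(x,x']$ of mass at most $m/3$ whose endpoints lie in $(x_-,x_+)$ at integer values of $t$. Put $Z(I):=Z(x)-Z(x')$. By (B), each Gaussian variable $Z(I)$ is at most $5m/12$ with probability greater than $1/2$. Hence $\e Z(I)\le5m/12$.

Since $\mu(I)\ge0$, with probability at least $3/4$ we have $Z(I)\ge-m/24$ for all $I\in\mathcal F$. The process $2\e Z-Z$ has the same law as $Z$. So with probability at least $3/4$, we have $Z(I)\le5m/6+m/24$ for all $I\in\mathcal F$. It follows that, with probability at least $1/2$, $\mu(I)\le11m/12$ for all $I\in\mathcal F$. This contradicts (A). \qed

\subsection{Other ensembles: Proofs of Theorems \ref{t:lh} and \ref{t:gen}}

\begin{proof}[Proof of Theorem \ref{t:lh}]
Fix $n$ and $\beta$. The Laguerre ensemble is the limit of the Jacobi eigenvalues $a(1+\lambda_i)$ as $a\to\infty$. The Hermite ensemble is the limit of $\sqrt{2a}\lambda_i$ as $a=b\to\infty$. The densities converge pointwise, hence in total variation. After rescaling, $P$, $x_\pm$, and $\rho$ converge to the stated expressions.

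The joint laws of the eigenvalues and $(\gamma_m)$ are tight, and any limit point is a coupling. All constants are independent of $a,b$, so the moment bounds, including (\ref{eq:post}), pass to the limit by Fatou's lemma. At the finitely many jumps of $N_P$ and $Y_h$, we use one-sided continuity. Statements (A) and (B) also pass to the limit. Corollary \ref{c:eig} and Theorem \ref{t:low} then follow as before.
\end{proof}

For Theorem \ref{t:gen}, we need the following known results. Let $\sigma$ be the semicircle law on $[-1,1]$, and let $\epsilon_l:=\mu_W(\Sigma_l)$.

\begin{fact}[Refs.~\cite{Shc13,Shc14,BG24}] \label{f:gen}
For a regular ensemble:
\begin{enumerate}
\item[(i)] All eigenvalues lie in any given neighborhood of the support with probability tending to $1$.
\item[(ii)] For each smooth compactly supported $\phi$, $\sum_i\phi(\lambda_i)-n\int\phi\,\mathrm d\mu_W$ is bounded in $L^2$.
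\item[(iii)] The increasing map $T_l$ that sends $\epsilon_l\sigma$ to $\mu_W|_{\Sigma_l}$ is analytic near $[-1,1]$, with $T_l'>0$.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem \ref{t:gen}]
We use the change of variables of Shcherbina \cite{Shc14}. Let $\mathcal U$ be a small closed interval containing $[-1,1]$ in its interior. By Fact \ref{f:gen}, with high probability all eigenvalues lie in the sets $T_l(\mathcal U)$, and their numbers $n_l$ in these sets differ from $n\epsilon_l$ by tight amounts.

Fix $\epsilon>0$. Outside an event of probability $\epsilon$, only boundedly many vectors $(n_l)$ occur, each with probability bounded below. We condition on one of them and on the event that all eigenvalues lie in the sets $T_l(\mathcal U)$. Passing to a subsequence, we may assume that the numbers $n_l-n\epsilon_l$ converge.

Pull the eigenvalues back by $T_l$. Let $\nu_l$ be the resulting empirical measure minus $n_l\sigma$. The kernels
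\begin{equation}
L_{ll}(x,y):=\log\frac{T_l(x)-T_l(y)}{x-y},\qquad L_{lk}(x,y):=\log|T_l(x)-T_k(y)|\quad(l\ne k)
\end{equation}
are analytic near $\mathcal U^2$. The equilibrium condition on $\Sigma_l$ reads
\begin{equation}
W(T_l(x))=2\epsilon_lx^2+2\sum_k\epsilon_k\int L_{lk}(x,y)\,\mathrm d\sigma(y)+\textnormal{const}.
\end{equation}
By analyticity, it holds on all of $\mathcal U$. Take as reference law the product of Hermite ensembles of sizes $n_l$, scaled to $[-1,1]$. The pulled-back law then has relative density proportional to $1\{\textnormal{all points in }\mathcal U\}e^{\mathcal Q}$, where
\begin{multline}
\mathcal Q:=\frac\beta2\sum_{l,k}\iint L_{lk}\,\mathrm d\big(\nu_l+(n_l-n\epsilon_l)\sigma\big)\,\mathrm d\big(\nu_k+(n_k-n\epsilon_k)\sigma\big)\\
+\sum_l\int\Big[\Big(1-\frac\beta2\Big)\log T_l'(x)+\beta(n_l-n\epsilon_l)x^2\Big]\mathrm d\nu_l(x).
\end{multline}

Let $\mathbb P$ be the product of the Hermite couplings, with fields $X_l$. Let $\mathbb P'$ be $\mathbb P$ reweighted by this relative density. By Cauchy's formula, $\mathcal Q$ is a continuous function of the restrictions of $\Psi_1,\ldots,\Psi_L$ to an ellipse $\eta=\eta_0$ around $\mathcal U$, in the $L^1$ norm.

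Under $\mathbb P$, (\ref{eq:post}) applies on the part of the ellipse where $\sin\theta\ge n^{-1/4}$. On the rest, $\Psi_l$ is bounded by a constant times $\sup|N-t|$, which is $O(\log n)$ with high probability. Hence $\mathcal Q$ differs from a fixed function of $X_1,\ldots,X_L$ by $o(1)$ in $\mathbb P$-probability.

Under $\mathbb P'$, Fact \ref{f:gen}(ii) and the uniform boundedness principle show that $\int(z-x)^{-1}\,\mathrm d\nu_l(x)$ is bounded in $L^2$, uniformly on the ellipse. Thus $\mathcal Q$ is tight under both measures. It follows that the normalizing constants are bounded above and below, and that the densities $\mathrm d\mathbb P'/\mathrm d\mathbb P$ are uniformly integrable. Along a further subsequence, they differ by $o(1)$ in $L^1(\mathbb P)$ from a fixed function of the fields. That function is within $\epsilon$ in $L^1$ of a function of the first $k$ coefficients of the fields, for some $k$ independent of $n$.

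Under $\mathbb P'$, the remaining coefficients are therefore within $O(\epsilon)$ of independent standard Gaussians in total variation. Correct them on an event of probability $O(\epsilon)$, and replace the first $k$ coefficients by fresh standard Gaussians. We obtain independent fields with exactly the law of $X$. Outside that event, each process $Y_h$ changes by a tight amount in the supremum norm.

For the $l$th ensemble, choose $h=C'_W(n_l/n)\sqrt{\log n/\beta}$ with a large constant $C'_W$. Then $Y_h$, as a function of $\theta$, does not depend on $n_l$. Let $Y^{(n)}$ be the sum of these processes, transported by the maps $T_l$. The bound (\ref{eq:kmt}) holds with $\mathbb P$-probability tending to $1$. By uniform integrability, it also holds with $\mathbb P'$-probability tending to $1$. Tight errors are negligible compared with $\sqrt{\log n}$. Averaging over $(n_l)$ and letting $\epsilon\to0$ proves the upper bound.

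By uniform integrability again, (A) and (B) transfer to $\Sigma_1$, with the masses changed by a factor $1+o(1)$. The last two paragraphs of the proof of Theorem \ref{t:low} give the lower bound.
\end{proof}

\end{document}
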